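# Boost-invariant spacetimes with anti-de Sitter asymptotics. Global existence and convergence to Bjorken flow for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the characteristic initial value problem for the five-dimensional Einstein vacuum equations with negative cosmological constant, in the boost-invariant class that models an expanding plasma. The data are smooth, have arbitrary size, and contain a marginally trapped orbit. First, we reduce the field equations to one autonomous nonlocal transport equation, which we solve by a weighted maximum principle. Second, we show that the product of the lapse and the area of the apparent horizon is monotone, and we deduce global existence and convergence to the Janik–Peschanski geometry. Third, we prove that the boundary energy density obeys Bjorken's law, that the hydrodynamic gradient expansion is valid to all orders, and that any two solutions agree, after a change of scale, up to exponentially small terms.

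## 1. Introduction

### 1.1 The class of boost-invariant spacetimes

**The hydrodynamization problem.** We study five-dimensional spacetimes with $\mathrm{Ric}=-4g$ whose conformal boundary is the interior of a future light cone in Minkowski space, with metric $-d\tau^2+\tau^2dy^2+dy_\perp^2$. The symmetries are the boosts $y\mapsto y+\mathrm{const}$, the reflection $y\mapsto-y$, and the Euclidean motions of $y_\perp\in\mathbb R^2$.

In the AdS/CFT correspondence, such a spacetime represents a plasma expanding after a heavy-ion collision, and it determines an energy density $\varepsilon(\tau)$. For the perfect-fluid flow of Bjorken [3], $\varepsilon$ is proportional to $\tau^{-4/3}$. The problem is to prove that solutions starting far from equilibrium exist for all proper times and are eventually described by hydrodynamics.

**Formal and numerical background.** Janik and Peschanski [17] assumed a power law for $\varepsilon$ and found that bounded curvature of the scaling limit selects the exponent $4/3$. Viscous corrections were computed by Janik [16] and by Heller and Janik [11]. Regular formal expansions in ingoing null coordinates were constructed by Heller et al. [14] and, to all orders, by Kinoshita et al. [19]. The series was computed numerically to order 240 in [13] and completed to a transseries in [1].

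Beuf et al. [2] pointed out that it is not obvious how to prove the approach to this regime on the gravity side. The simulations in [5, 12, 18] support the following expectation, formulated by Chesler and Yaffe [5]: at late times the data are remembered only through one energy scale, up to exponentially decreasing corrections.

**Rigorous background.** Local existence with anti-de Sitter asymptotics goes back to Friedrich [10] and Enciso and Kamran [9]. The closest global results are due to Holzegel and Smulevici [15], in spherical symmetry, and to Dunn and Warnick [8], in toroidal symmetry. Both concern small perturbations of a static black hole with time-independent boundary data. In our problem the boundary shears the symmetry orbits for all time, and there is no conserved energy. To our knowledge, no global existence or convergence theorem was available in the boost-invariant class, even near the formal solution.

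**Areal gauge.** We set $v=\frac32\tau^{2/3}$ and write
$$g=z^{-2}\big(-af\,dv^2-2a\,dv\,dz+e^{B}dy_\perp^2+e^{-2B}dy^2\big),\tag{1.1}$$
where $a>0$, $f$, $B$ depend on $(v,z)$. The slices of constant $v$ are ingoing and null, and $z^{-3}$ is the area density of the orbits. An orbit is marginally trapped when $f=0$. The conformal boundary is $z=0$, where we impose
$$a(v,0)=1,\qquad B(v,0)=-\log(2v/3).\tag{1.2}$$
The metrics of [5] can be put in this form; see Appendix A. We also set
$$\bar B(v,z)=-\log\frac{2v}3-\frac zv+\frac{z^2}{4v^2}.$$

**Definition 1.1.** An **initial data set** consists of numbers $v_0,h_0>0$ and a function $\mathring B\in C^\infty([0,h_0])$ with $\mathring B=\bar B(v_0,\cdot)+O(z^4)$.

A **development** on $[v_0,v_*)$ consists of a smooth function $h(v)>0$ and functions $a,f,B$, smooth on $\{0\le z\le h(v)\}$, such that (1.1) solves $\mathrm{Ric}=-4g$ for $z>0$, the conditions (1.2) hold, and
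$$f(v,h(v))=0,\qquad h(v_0)=h_0,\qquad B(v_0,\cdot)=\mathring B.$$

The condition on the Taylor expansion of $\mathring B$ is necessary (Proposition 2.2). The curve $z=h(v)$ is the apparent horizon, and we write $a_h(v)=a(v,h(v))$.

**Boundary stress tensor.** Let $\mathcal G$ be the Gauss curvature of the $(v,z)$ part of $g$. The energy density is
$$\varepsilon(\tau)=\tfrac14\,\tau^{-4/3}\lim_{z\to0}z^{-4}(\mathcal G+1).\tag{1.3}$$
This is the holographic energy density in the units of [5]. The pressures are $p_L=-\varepsilon-\tau\varepsilon'$ and $p_T=\varepsilon+\frac12\tau\varepsilon'$; see [17].

### 1.2 Global existence and late-time behavior

**The geometry.** Our first result constructs the exterior of the apparent horizon.

**Theorem 1.2 (Global existence for large data).** *Every initial data set has a unique development on $[v_0,\infty)$, and the following properties hold.*

- ***Monotonicity.*** *The functions $h^{-3}$ and $a_hh^{-3}$ are non-decreasing.*
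- ***Finite final area.*** *The limit $h_\infty=\lim_{v\to\infty}h(v)$ is positive.*
- ***Convergence.*** *For every $j$, with norms taken on $[0,h(v)]$,*
$$\|B_z\|_{C^j}+\|a-1\|_{C^j}+\|f-(1-z^4/h_\infty^4)\|_{C^j}=O(1/v).$$

The limit is the Janik–Peschanski geometry in the gauge (1.1). Since $h'\le0$, the inner boundary is spacelike or null, and no signal enters the domain through it.

**The energy density.** We define a scale $\Lambda>0$ by $\pi\Lambda^{2/3}=1/h_\infty$, and a function $\mathfrak e$ by
$$\varepsilon(\tau)=\frac{3\pi^4\Lambda^4}{4(\Lambda\tau)^{4/3}}\;\mathfrak e(u),\qquad u=\frac{h_\infty}{v}=\frac2{3\pi(\Lambda\tau)^{2/3}}.$$

**Theorem 1.3 (The hydrodynamic attractor).** *There exist numbers $\mathfrak e_0,\mathfrak e_1,\dots$ and $c_*>0$, independent of the data, with the following properties.*

1. ***Gradient expansion.*** *For every initial data set, $\mathfrak e$ extends smoothly to $u=0$, with Taylor series*
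$$\sum_{j\ge0}\mathfrak e_ju^j=1-u+\frac{1+2\log2}{8}\,u^2+\cdots.$$
2. ***Exponential loss of memory.*** *If $\mathfrak e$ and $\tilde{\mathfrak e}$ arise from any two initial data sets, then $\mathfrak e-\tilde{\mathfrak e}$ and each of its derivatives are $O(e^{-c_*/u})$ as $u\to0$.*

With the temperature defined by $\varepsilon=\frac34\pi^4T^4$, it follows that
$$\frac{p_T-p_L}{\varepsilon}=-\frac{u\,\mathfrak e'(u)}{\mathfrak e(u)}=\frac{2}{3\pi\tau T}+O\big((\tau T)^{-2}\big).$$
This is the Navier–Stokes law, with the ratio $1/4\pi$ of shear viscosity to entropy density found by linear response in [23].

### 1.3 Organization of the paper

**Part I: Formulation.**

- Section 2 reduces the field equations to one evolution equation.
- Section 3 proves a weighted maximum principle and local existence.

**Part II: Global dynamics.**

- Section 4 proves monotonicity, the area bound, and global existence.
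- Section 5 completes the proofs of both theorems.
- Section 6 lists some remaining questions.

Appendix A derives the field equations.

| Symbol | Meaning |
|---|---|
| $a,\ f,\ B$ | lapse, blackening factor, anisotropy |
| $h,\ m$ | position of the apparent horizon, Hawking mass |
| $s,\ x,\ U$ | time, radial coordinate and shear, normalized by $h$ |
| $\eta=h/v$ | gradient parameter |

# Part I. Formulation

## 2. Reduction to one evolution equation

### 2.1 Field equations and energy identity

We set
$$L=\partial_v-\tfrac12f\partial_z,\qquad Y=LB,\qquad m=z^{-4}(1-f/a).$$
The following statement is proved in Appendix A.

**Proposition 2.1 (Field equations).** *For $z>0$, the Einstein equations for (1.1) are equivalent to*
$$a_z=-\tfrac12zaB_z^2,\qquad zf_z=4(f-a),\qquad zY_z=\tfrac32Y-\tfrac34fB_z,\tag{2.1}$$
$$Lm=\frac{Y^2}{az^3}.\tag{2.2}$$
*Moreover, (2.1) implies*
$$(L\log a)_z=aB_z^2-\tfrac32B_zY,\tag{2.3}$$
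$$\mathcal G+1=\frac3a\Big(a-f-\tfrac12z^2B_zY\Big).\tag{2.4}$$

**The Kodama current.** For a function $\varphi(v,z)$, we define
$$\mathcal S\varphi=(z^{-3}\varphi_z)_v+\big(z^{-3}(\varphi_v-f\varphi_z)\big)_z=\frac2{z^4}\Big(z(L\varphi)_z-\tfrac32L\varphi+\tfrac34f\varphi_z\Big).$$
The last equation in (2.1) is $\mathcal SB=0$. The energy and flux associated with the Kodama vector $a^{-1}\partial_v$ [20] are
$$e_\varphi=\frac{f\varphi_z^2}{2az^3},\qquad p_\varphi=\frac{\varphi_v(\varphi_v-f\varphi_z)}{az^3}=\frac{(L\varphi)^2-\frac14f^2\varphi_z^2}{az^3}.$$
The first two equations in (2.1) give $m_z=-e_B$. Since $(f/a)_v=-z^4m_v$, they also give
$$\partial_ve_\varphi+\partial_zp_\varphi=\frac{\varphi_v\,\mathcal S\varphi}{a}+\frac z2\big(B_z^2\,p_\varphi-\varphi_z^2\,m_v\big).\tag{2.5}$$

**Propagation of the mass equation.** Assume (2.1). Equation (2.2) then reads $m_v=p_B$, and (2.5) with $\varphi=B$ gives $\big(a(m_v-p_B)\big)_z=0$. It therefore suffices to impose (2.2) on $z=h(v)$. There $m=h^{-4}$ and $m_z=0$, so that (2.2) is equivalent to
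$$\nu:=-\frac{h'}{h}=\frac{h\,Y(v,h)^2}{4a_h}\ge0.\tag{2.6}$$

### 2.2 The normalized equation

**Two integral operators.** In the normalized variable $x$, function spaces refer to $[0,1]$, a prime denotes $\partial_x$, and $\|\cdot\|$ is the $L^2$ norm.

For smooth $\varphi$, the equation $xY'=\frac32Y-\frac34\varphi$ has exactly one smooth solution, because $x^{3/2}$ is not smooth. It is
$$K\varphi=\tfrac12\varphi(0)+\tfrac32\varphi'(0)x-\tfrac34\int_0^1t^{-5/2}\big(\varphi(tx)-\varphi(0)-\varphi'(0)tx\big)\,dt.$$
The operator $K$ is bounded on $C^j$ for $j\ge2$. It acts on Taylor series by $Kx^i=3x^i/(6-4i)$. Hence $P=\frac12+K$ multiplies $1,x,x^2,x^3$ by $1,2,-1,0$, respectively.

For $U\in C^\infty$, we set
$$a[U]=\exp\Big(-\frac12\int_0^x\xi U^2d\xi\Big),\qquad f[U]=4x^4\int_x^1\frac{a(\xi)-a_4\xi^4}{\xi^5}\,d\xi,$$
$$\kappa[U]=\frac{\big(K(fU)(1)\big)^2}{4a(1)},\qquad F(U)=\big(P(fU)-\kappa xU\big)'.$$
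Here $a_4$ is the coefficient of $x^4$ in the Taylor series of $a$, and $f_4$ below has the same meaning for $f$.

The linear map $a\mapsto f$ is bounded on $C^j$ for $j\ge5$. Indeed, it sends $x^i$ to $4(x^i-x^4)/(4-i)$ for $i\le3$, it annihilates $x^4$, and it sends $\varphi=O(x^5)$ to $4x^4\int_0^1\xi^{-5}\varphi\,d\xi-4\int_0^1t^{-5}\varphi(tx)\,dt$. Consequently, the maps $F:C^{j+1}\to C^j$ for $j\ge4$ and $\kappa:C^5\to\mathbb R$ are smooth, with derivatives bounded on bounded sets.

**Boundary jets.** If $U=b_0+b_1x+b_2x^2+O(x^3)$, then $f=1-\frac12b_0^2x^2+O(x^3)$ and
$$F(U)=(2b_1-\kappa b_0)+(b_0^3-2b_2-2\kappa b_1)x-3\kappa b_2x^2+O(x^3).\tag{2.7}$$
We introduce
$$\mathcal B_\eta=\big\{U\in C^\infty:\ U=-\eta+\tfrac12\eta^2x+O(x^3)\big\},\qquad\mathcal B=\bigcup_{\eta\in\mathbb R}\mathcal B_\eta.$$
Given $\kappa(s)$, the equation $U_s=F(U)$ induces through (2.7) a system of ordinary differential equations for $(b_0,b_1,b_2)$. This system is solved by $(-\eta,\frac12\eta^2,0)$ whenever
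$$\eta_s=-\eta^2-\kappa\eta.\tag{2.8}$$
Thus $\mathcal B$ is invariant. For $U\in\mathcal B_\eta$, we compute
$$a=1-\tfrac14\eta^2x^2+\tfrac16\eta^3x^3+O(x^5),\qquad f=1-\tfrac12\eta^2x^2+\tfrac23\eta^3x^3+f_4x^4+O(x^5).\tag{2.9}$$
In particular $a_4=0$. Since $a$ is non-increasing, we have on $\mathcal B$
$$xf'=4(f-a),\qquad f(1)=0,\qquad0\le f\le a\le1.\tag{2.10}$$

**Proposition 2.2 (Equivalence).** *Under the change of variables*
$$x=z/h,\qquad ds=dv/h,\qquad U=hB_z,$$
*developments correspond exactly to smooth solutions of*
$$U_s=F(U),\qquad h_s=-\kappa[U]\,h,\qquad v_s=h,\tag{2.11}$$
*with $U(0,\cdot)\in\mathcal B_{h_0/v_0}$. One has $U(s,\cdot)\in\mathcal B_\eta$ with $\eta=h/v$, that is, $B=\bar B+O(z^4)$. Moreover,*
$$\varepsilon=\tfrac34\,\tau^{-4/3}h^{-4}E[U],\qquad E[U]=-f_4-\tfrac9{16}\eta^4.\tag{2.12}$$

*Proof.* Consider a development. Smoothness of $f$ and the equation $zf_z=4(f-a)$ force $a_4=0$. Hence (2.1) says that $a=a[U]$, $f=f[U]$ and $hY=K(fU)$, while (2.6) says that $h_s=-\kappa h$. The derivative of $B$ at fixed $x$ is therefore $\partial_sB=P(fU)-\kappa xU$, which gives (2.11).

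At $x=0$, condition (1.2) yields $b_0=-h/v$. The function $\eta=h/v$ satisfies (2.8), and (2.7) then forces $b_1=\frac12\eta^2$ and $b_2=0$.

Conversely, a solution of (2.11) remains in $\mathcal B_{h/v}$ by the invariance above. Setting $B=-\log(2v/3)+\int_0^xU\,d\xi$, we recover the formula for $\partial_sB$, and hence (2.1) and (2.6).

Finally, (2.9) gives $U\,K(fU)=\frac12\eta^2-\eta^3x+\frac98\eta^4x^2+O(x^3)$. By (2.4), we obtain $\mathcal G+1=3E[U]x^4+O(x^5)$, which is (2.12). ∎

The reduction of an Einstein system in a null areal gauge to one nonlocal transport equation goes back to Christodoulou [6].

## 3. Maximum principle and local existence

### 3.1 Weighted norms

Equation (2.11) reads
$$U_s=(cU)'+\big(K(fU)\big)',\qquad c=\tfrac12f-\kappa x.$$
The nonlocal term is singular like $1/x$. After $k$ derivatives, and with a suitable weight, the transport term produces a damping of size $k/x$ that dominates it. At the horizon, this damping is the enhanced red-shift of Dafermos and Rodnianski [7].

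For an integer $k\ge12$, we set
$$\alpha=\frac{k+1/2}{5},\qquad\sigma=\frac1{k+1/2},\qquad[\varphi]_k=\sup_{0<x\le1}x^\alpha|\varphi^{(k)}(x)|.$$
Given $0<A\le M$, we call $\varphi$ **$(A,M)$-bounded** if $\|\varphi\|\le A$ and $[\varphi]_k\le M$. We also set
$$\omega(x)=(M/A)^\sigma x^{-1/5}\ge1,\qquad\mu=A^\sigma M^{1-\sigma}.$$
Then, for every $\delta>0$,
$$x^\alpha A\omega^{k+1/2}=M,\qquad x^\alpha A\omega^{k-1/2}\le\mu\le\delta M+C_\delta A.\tag{3.1}$$
In this section all constants may depend on $k$.

**Lemma 3.1 (Interpolation).** *If $\varphi$ is $(A,M)$-bounded, then $|\varphi^{(i)}|\lesssim A\omega^{i+1/2}$ for $0\le i\le k$. Moreover, $\|\varphi\|_{C^j}\lesssim\mu$ whenever $j+1<k-\alpha$, and in particular for $j=5$.*

*Proof.* On intervals of length between $1/2$ and $1$, the Gagliardo–Nirenberg inequality [22] states that
$$\|\varphi^{(i)}\|_{L^\infty}\lesssim\|\varphi\|_{L^2}^{1-\theta}\|\varphi^{(k)}\|_{L^\infty}^\theta+\|\varphi\|_{L^2},\qquad\theta=\frac{i+1/2}{k+1/2}.$$
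We apply it on $[\min(x,\frac12),1]$, where $|\varphi^{(k)}|\lesssim Mx^{-\alpha}$. This proves the first claim.

Since $\int_0^1\xi^{k-j-2-\alpha}d\xi<\infty$, Taylor's formula at $x=1$ gives $\|\varphi\|_{C^{j+1}}\lesssim M$. Interpolation between $C^{j+1}$ and $L^2$ gives the second claim. ∎

**Lemma 3.2 (The metric coefficient).** *Let $U,W\in\mathcal B$.*

1. *If $U$ is $(A,M)$-bounded with $A\le A_0$, then $|f[U]^{(j)}|\le C(A_0)\,(1+A^2\omega^{j-1})$ for $1\le j\le k+1$.*
2. *If $U,W$ have $C^{k+1}$ norm at most $N$ and $U-W$ is $(A,M)$-bounded, then $|(f[U]-f[W])^{(j)}|\le C(N)\,A\omega^{k-1/2}$ for $0\le j\le k+1$.*

*Proof.* Set $q=aU^2$ and $G=f'/x$. From $a'=-\frac12xq$ and (2.10), we find
$$xG'=2G+2q,\qquad f''=3G+2q,$$
$$G(1)=-4a(1),\qquad G'(1)=2G(1)+2q(1),\qquad G''(1)=G'(1)+2q'(1).$$
Since $(x^{i-2}G^{(i)})'=2x^{i-3}q^{(i)}$, we have
$$G^{(i)}(x)=\begin{cases}\displaystyle 2\int_0^1t^{i-3}q^{(i)}(tx)\,dt,&i\ge3,\\[2mm] \displaystyle x^{2-i}G^{(i)}(1)-2\int_1^{1/x}t^{i-3}q^{(i)}(tx)\,dt,&i\le2.\end{cases}$$
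Let $0<\gamma\le i+1$. Then $i-2>\gamma/5$ if $i\ge3$, and $i-2<\gamma/5$ if $i\le2$. As $\omega(tx)=t^{-1/5}\omega(x)$, a bound $|q^{(i)}|\lesssim\omega^\gamma$ implies the same bound for the corresponding integral.

In case 1, Lemma 3.1 and induction give $|a^{(i)}|\lesssim\omega^i$ and $|q^{(i)}|\lesssim A^2\omega^{i+1}$ for $i\le k$. Hence $|G^{(i)}|\lesssim1+A^2\omega^{i+1}$, which proves the claim for $j\ge2$. For $j=1$, we use
$$|f'|=4a(1)x^3+2x^3\int_x^1\xi^{-3}q\,d\xi\le4+2A^2.$$

In case 2, let $\Delta$ denote differences. The function $\Delta a$ is the product of $\int_0^x\xi(U+W)(U-W)\,d\xi$ and a function bounded in $C^{k+1}$. Thus $|\Delta a(1)|\lesssim A$ and $|\Delta q^{(i)}|\lesssim A\omega^{i+1/2}$. The relations above are linear in $(a(1),q)$, so $|\Delta f^{(j)}|\lesssim A\omega^{j-3/2}$ for $j\ge2$. For $j=0,1$, we integrate from $\Delta f(0)=\Delta f'(0)=0$. ∎

**The nonlocal term.** Differentiating the equation for $K\varphi$, we obtain
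$$(K\varphi)^{(k)}=-\tfrac34\int_0^1t^{k-5/2}\varphi^{(k)}(tx)\,dt,\qquad x(K\varphi)^{(k+1)}=-\tfrac34\varphi^{(k)}-(k-\tfrac32)(K\varphi)^{(k)}.$$
Therefore
$$x^{\alpha+1}\big|(K\varphi)^{(k+1)}\big|\le\frac34\Big(1+\frac{k-3/2}{k-3/2-\alpha}\Big)[\varphi]_k\le2[\varphi]_k.\tag{3.2}$$
The final constant does not depend on $k$.

### 3.2 The maximum principle

Let $U\in\mathcal B$ and $c=\frac12f[U]-\kappa[U]x$. For a function $V$ that is $C^1$ in $s$ with values in $C^\infty$, we define the **defect**
$$\rho=x^{\alpha+1}\big|V_s^{(k)}-cV^{(k+1)}-(k+1)c'V^{(k)}\big|.$$
We write $\partial_s^+$ for the upper right derivative.

**Lemma 3.3 (Maximum principle).** *Suppose that, at some time, $\alpha\min a[U]\ge16$, $[V]_k>0$, and $\rho\le(7+\beta x)[V]_k$ on $(0,1]$. Then $\partial_s^+[V]_k\le(\beta-1)[V]_k$ at that time.*

*Proof.* The function $Z=x^\alpha V^{(k)}$ satisfies $|Z_s-cZ'+dZ/x|=\rho/x$, where, by (2.10),
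$$d=\alpha c-(k+1)xc'=\tfrac12\alpha f+2(k+1)(a-f)+(k+1-\alpha)\kappa x\ge\tfrac12\alpha a\ge8.$$
The derivative $\partial_s^+\max|Z|$ is the largest value of $\operatorname{sgn}(Z)Z_s$ at the maximum points of $|Z|$. Such a point lies in $(0,1]$. There we have $c\operatorname{sgn}(Z)Z'\le0$, since $c(1)\le0$. Hence
$$\operatorname{sgn}(Z)Z_s\le(\beta-1/x)[V]_k\le(\beta-1)[V]_k.\qquad∎$$

**Lemma 3.4 (Bounds on the defect).** *Let $U\in\mathcal B$ and $f=f[U]$.*

1. *If $U,\tilde U,V$ are $(A,M)$-bounded with $A\le A_0$, and $V_s=(cV)'+(K(f\tilde U))'$, then*
$$\rho\le3M+C_1A+C_1A^2Mx,\qquad C_1=C_1(k,A_0)\ge1.$$
2. *If $W\in\mathcal B$, the $C^{k+1}$ norms of $U,W$ are at most $N$, and $V=U-W$ satisfies $V_s=F(U)-F(W)+R$, then*
$$\rho\le3[V]_k+C_2\|V\|+\|R\|_{C^k},\qquad C_2=C_2(k,N)\ge1.$$

*Proof.* In case 1, the Leibniz rule and (3.2) give
$$\rho\le Cx^{\alpha+1}\sum_{j=2}^{k+1}\big|f^{(j)}V^{(k+1-j)}\big|+2[f\tilde U]_k.$$
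By Lemmas 3.1 and 3.2, each summand is $\lesssim A\omega^{k-1/2}+A^3\omega^{k+1/2}$. Likewise $|f^{(j)}\tilde U^{(k-j)}|\lesssim A\omega^{k-1/2}$ for $j\ge1$, so that $[f\tilde U]_k\le M+C\mu$. Thus $\rho\le2M+C\mu+CA^2Mx$, and (3.1) concludes.

In case 2, take $A=\|V\|$ and $M=A+[V]_k$; the case $V=0$ is trivial. We have
$$F(U)-F(W)=(cV)'+\big(K(fV)\big)'+\big(P(\Delta f\,W)-\Delta\kappa\,xW\big)'.$$
Since $f$ is bounded in $C^{k+1}$, the first two terms contribute at most $2M+C\mu$ to $\rho$. The third contributes at most $C\mu$, by Lemma 3.2, estimate (3.2), and $|\Delta\kappa|\lesssim\|V\|_{C^5}\lesssim\mu$. We conclude with (3.1). ∎

### 3.3 Local existence

**Proposition 3.5 (Local well-posedness).** *For each $\mathring U\in\mathcal B$, the equation $U_s=F(U)$ has a unique smooth solution with this initial value on some interval $[0,s_1]$. The time $s_1>0$ is uniform on subsets of $\mathcal B$ that are bounded in $C^\infty$.*

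*Proof.* *Step 1: A convex set.* The map
$$\Pi U=U+\big(\tfrac12U(0)^2-U'(0)\big)x-\tfrac12U''(0)x^2$$
takes values in $\mathcal B$, fixes $\mathcal B$, and preserves $[\cdot]_k$. Let $A>0$ bound $\|U\|$ and $\|\Pi U\|$ on the ball $\|U-\mathring U\|_{C^2}\le1$. Choose $k_0$ so that $\alpha e^{-A^2/2}\ge16$ for $k\ge k_0$. With $C_1=C_1(k,A)$, set
$$M_k(s)=\big(C_1A+[\mathring U]_k\big)e^{C_1A^2s}.$$
Let $\mathcal C$ be the set of all $U\in C([0,s_1];C^\infty)$ that stay in this ball and satisfy $[U(s)]_k\le M_k(s)$ for all $k\ge k_0$. It is non-empty, closed and convex.

*Step 2: A fixed point.* Given $U\in\mathcal C$, compute $f$ and $c$ from $\Pi U$, and solve
$$V_s=(cV)'+\big(K(fU)\big)',\qquad V(0)=\mathring U.$$
As $c>0$ at $x=0$ and $c\le0$ at $x=1$, backward characteristics stay in $[0,1]$. Hence $V\in C^1([0,s_1];C^\infty)$ exists and depends continuously on $U$.

While $V$ stays in the ball, the equality $[V]_k=M_k$ implies $\partial_s^+[V]_k<\partial_sM_k$, by Lemmas 3.3 and 3.4. Therefore $[V]_k\le M_k$. This bounds $V$ and $V_s$ in every $C^j$, uniformly for $s_1\le1$. For small $s_1$, the function $V$ thus remains in the ball.

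By Ascoli's theorem, the map $U\mapsto V$ sends $\mathcal C$ into a compact subset of $\mathcal C$. The Schauder–Tychonoff theorem gives a fixed point. Since $\Pi$ preserves $b_0$, the jets of the fixed point obey the system induced by (2.7). It therefore lies in $\mathcal B$ and solves $U_s=F(U)$. Smoothness in $s$ follows from the equation.

*Step 3: Uniqueness.* Let $V$ be the difference of two solutions, and take $k$ large. We have $\partial_s^+\|V\|\lesssim\|V\|_{C^5}\lesssim\|V\|+[V]_k$. By Lemmas 3.3 and 3.4, $\partial_s^+[V]_k\le0$ whenever $[V]_k\ge C_2\|V\|>0$. Hence $\Phi=\max([V]_k,C_2\|V\|)$ satisfies $\partial_s^+\Phi\lesssim\Phi$ wherever it is positive, and so $\Phi\equiv0$. ∎

# Part II. Global dynamics

## 4. Geometric monotonicity and global existence

### 4.1 The lapse-weighted horizon area

Throughout this section we consider the maximal development of an initial data set. For cosmological spacetimes with torus symmetry, Le Floch and LeFloch [21, Section 8] use monotone lapse-weighted volumes in areal gauge, and bound the lapse as long as a single length does not collapse. We use a technique of the same type. Here the area has a spacelike gradient, and the sign comes from Hardy's inequality instead of an energy condition.

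**Proposition 4.1 (Monotonicity formula).** *With $D(v)=\int_0^haB_z^2\,dz$, one has*
$$\frac d{dv}\log\frac{a_h}{h^3}\ge\frac14D.\tag{4.1}$$

*Proof.* We integrate the last equation in (2.1) from the horizon:
$$Y(z)=\Big(\frac zh\Big)^{3/2}Y(h)+\frac34\int_1^{h/z}t^{-5/2}(fB_z)(tz)\,dt.$$
For $t\ge1$, we have $0\le f(tz)\le a(tz)\le a(z)^{1/2}a(tz)^{1/2}$. Minkowski's inequality, the value $\int_1^\infty t^{-3}dt=\frac12$, and (2.6) give
$$\|a^{-1/2}Y\|_{L^2(0,h)}\le\nu^{1/2}+\tfrac38D^{1/2}.\tag{4.2}$$
The function $L\log a$ vanishes at $z=0$ and equals $(\log a)_v$ at $z=h$. Integrating (2.3), we find
$$(\log a)_v(v,h)\ge\tfrac7{16}D-\tfrac32(D\nu)^{1/2}\ge\tfrac14D-3\nu.$$
Since $h'a_z\ge0$ and $(\log h^{-3})'=3\nu$, this proves (4.1). ∎

As $a_h\le1$, we deduce
$$a_h(v)\ge a_h(v_0)\frac{h(v)^3}{h_0^3},\qquad\int_{v_0}^v(D+\nu)\,dv'\le4\log\frac1{a_h(v_0)}+13\log\frac{h_0}{h(v)}.\tag{4.3}$$

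### 4.2 Boundedness of the area

The boundary does work on the bulk, so the horizon area could a priori become infinite. We exclude this because the integral in (4.3) grows only logarithmically with the area, whereas the relative strength of the forcing decays like a power.

**Proposition 4.2 (Uniform bounds).** *There exist $h_*,a_*,A_0>0$ such that $h\ge h_*$, $a\ge a_*$ and $\|U\|\le A_0$ throughout the development. Moreover, $\int\|U\|^2ds<\infty$.*

*Proof.* *Step 1: Rescaling.* The problem is invariant under $(v,z)\mapsto(\lambda v,\lambda z)$, $B\mapsto B-\log\lambda$. This multiplies $v_0,h_0$ by $\lambda$ and preserves $a_h(v_0)$ and $U$. We apply it with $\lambda$ large and keep the same notation, so that $v_0\ge1$. Constants implied by $\lesssim$ in this proof are absolute. Set
$$\psi=B-\bar B=O(z^4),\qquad Q(v)=\int_0^1z^{-3}\psi_z^2\,dz.$$
As $\lambda\to\infty$, both $Q(v_0)$ and $m(v_0,1)$ tend to zero. We consider an interval $[v_0,v_1]$ on which
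$$h\ge2,\qquad m(v,1)\le\tfrac12,\qquad Q\le1,\tag{4.4}$$
and we improve these bounds.

*Step 2: The metric on $0<z\le1$.* The functions $\bar B_v,\bar B_z,\bar B_{zz},L\bar B$ are $O(1/v)$. From $Q\le1$ and the Cauchy–Schwarz inequality,
$$-\log a=\frac12\int_0^z\zeta(\bar B_z+\psi_z)^2d\zeta=\frac{z^2}{4v^2}+O(z^3).$$
Hence $a\gtrsim1$. We also have $f\gtrsim1$, since
$$z^{-4}f(z)=f(1)+4\int_z^1a\zeta^{-5}d\zeta\ge a(1)\big(z^{-4}-m(v,1)\big).$$

The functions $\hat a=a-1+z^2/(4v^2)$ and $\hat f=f-1+z^2/(2v^2)$ satisfy $|\hat a|\lesssim z^3$ and $z\hat f_z=4(\hat f-\hat a)$. Integrating from $z=1$, we obtain $|\hat f|+z|\hat f_z|\lesssim z^3$.

A direct calculation shows that $\mathcal S\bar B$ vanishes when $f$ is replaced by $1-z^2/(2v^2)$. Therefore
$$\mathcal S\psi=(z^{-3}\hat f\bar B_z)_z,\qquad|\mathcal S\psi|\lesssim\frac1{vz}.\tag{4.5}$$

*Step 3: The derivatives of $\psi$.* Set
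$$\Theta=D+\nu+v^{-2},\qquad\Gamma=\Theta^{1/6}+\Theta^{1/2}.$$
By (4.2), the $L^2(0,1)$ norms of $B_z,Y,\psi_z,L\psi$ are $\lesssim\Theta^{1/2}$. Hölder's inequality gives
$$\|z^{-1}\psi_z\|_{L^2(0,1)}\le Q^{1/3}\|\psi_z\|_{L^2(0,1)}^{1/3}\lesssim\min(1,\Gamma).\tag{4.6}$$
Next, we have
$$(z^{-3/2}L\psi)_z=-\tfrac34z^{-5/2}f\psi_z+\tfrac12z^{3/2}\mathcal S\psi.$$
We integrate from a point of $[\frac12,1]$ at which $|L\psi|\lesssim\Theta^{1/2}$, and get
$$|L\psi(z)|\lesssim z^{3/2}\Theta^{1/2}+z\int_{1/2}^{1/z}t^{-3/2}\,\frac{|\psi_z(tz)|}{tz}\,dt.$$
The Cauchy–Schwarz and Minkowski inequalities now yield
$$\sup_{0<z\le1}|L\psi|+\|z^{-1}L\psi\|_{L^2(0,1)}\lesssim\Gamma.\tag{4.7}$$

*Step 4: A renormalized energy.* Let $\chi(z)=\min(1,2-2z)$ and
$$\mathcal E(v)=m(v,1)+\int_0^1\big(\chi e_\psi+(1-\chi)e_B\big)\,dz.$$
We use (2.5) for $\psi$ and for $B$, together with $m_v=p_B$ and $p_\psi|_{z=0}=0$. This gives
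$$\frac{d\mathcal E}{dv}=\int_0^1\chi\,\frac{\psi_v\mathcal S\psi}{a}\,dz+\int_0^1\chi\,\frac{B_z^2(L\psi)^2-\psi_z^2Y^2}{2az^2}\,dz-2\int_{1/2}^1(p_\psi-p_B)\,dz.$$
Since $\psi_v=L\psi+\frac12f\psi_z$, the first integral is $O(\Gamma/v)$ by (4.5)–(4.7). The third is $O(\Theta^{1/2}/v)$. In the second, the terms that are quartic in $\psi$ cancel:
$$\big|B_z^2(L\psi)^2-\psi_z^2Y^2\big|\lesssim\frac{|L\psi|\,|\psi_z|\,(|\psi_z|+|L\psi|)}v+\frac{\psi_z^2+(L\psi)^2}{v^2}.$$
In the cubic term we bound $L\psi$ by its supremum, and $z^{-1}\psi_z$ in $L^2$ by a constant. The second integral is then $O(\Gamma^2/v)$. Altogether,
$$\frac{d\mathcal E}{dv}\lesssim\frac{\Theta^{1/6}+\Theta}{v}.$$

*Step 5: Conclusion.* Let $\mathcal I=\int_{v_0}^{v_1}\Theta\,dv$. Hölder's inequality gives
$$\sup_{[v_0,v_1]}\mathcal E\lesssim m(v_0,1)+Q(v_0)+v_0^{-2}+(\mathcal I/v_0)^{1/6}+\mathcal I/v_0.$$
By (4.3) and $h\ge2$, we have $\mathcal I=O(\log\lambda)$ uniformly in $v_1$, while $v_0$ is proportional to $\lambda$. The right-hand side therefore tends to zero as $\lambda\to\infty$.

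Since $m_z\le0$, we have $h^{-4}\le m(v,1)\le\mathcal E$. We also have $Q\lesssim\mathcal E+v^{-2}$. For one large value of $\lambda$, the bounds (4.4) are thus strictly improved, and by continuity they hold on the whole development.

Now (4.3) gives $a\ge a_*$ and $\int D\,dv<\infty$. We have $\|U\|^2=h\int_0^hB_z^2dz$ with $h\le h_0$, and
$$\int_0^hB_z^2\,dz\le\int_0^1B_z^2\,dz+\int_1^hzB_z^2\,dz\lesssim1+\log(1/a_*).$$
Finally, $\int\|U\|^2ds\le a_*^{-1}\int D\,dv<\infty$. ∎

### 4.3 Higher regularity

**Proposition 4.3 (Global existence).** *The solution exists for all $s\ge0$, one has $v\to\infty$, and $U(s)\to0$ in $C^\infty$.*

*Proof.* Take any $k$ with $\alpha a_*\ge16$. Whenever $[U]_k\ge C_1A_0$, we apply Lemma 3.4 with $\tilde U=V=U$, $A=\|U\|$ and $M=[U]_k$. Lemma 3.3 then gives
$$\partial_s^+[U]_k\le C_1\|U\|^2\,[U]_k.$$
Since $\|U\|^2$ is integrable, $[U]_k$ is bounded. By Lemma 3.1, $U$ is bounded in $C^\infty$, and Proposition 3.5 extends it to all $s\ge0$. As $v_s=h\ge h_*$, we have $v\to\infty$.

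The integrable function $\|U\|^2$ has a bounded derivative, so it tends to zero. Interpolation gives convergence in every $C^j$. ∎

This proves Theorem 1.2, except for the rate of convergence.

## 5. The hydrodynamic attractor

### 5.1 Linearization and approximate solutions

The argument follows the pattern of center manifold theory [4], with $\eta$ as the slow variable; all the estimates are proved directly. By (2.8) and Proposition 4.3, $\eta=h/v$ decreases strictly to zero. The linearization of $F$ at zero is
$$\mathcal LV=\big(P(f_0V)\big)',\qquad f_0=1-x^4.$$
Recall that $\mathcal B_0$ is the space of smooth functions that are $O(x^3)$.

**Lemma 5.1 (Dissipation).** *The operator $\mathcal L$ is a bijection of $\mathcal B_0$, and*
$$\int_0^1x^{-3}V\,\mathcal LV\,dx\le-\tfrac14\|V\|^2,\qquad V\in\mathcal B_0.$$

*Proof.* Since $Px^3=0$, the operator $\mathcal L$ preserves $\mathcal B_0$. Given $\varphi\in\mathcal B_0$, set $R=\int_0^x\varphi\,d\xi=O(x^4)$. The equation $\mathcal LV=\varphi$ is equivalent to $x(f_0V)'-3f_0V=2xR'-3R$. Its only solution in $\mathcal B_0$ is
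$$V=\frac{x^3}{1-x^4}\int_x^1\xi^{-4}(3R-2\xi R')\,d\xi.$$

For the inequality, set $Y=K(f_0V)$ and $w=\frac12f_0V$. Both are $O(x^3)$. From $\mathcal LV=(Y+w)'$ and $xY'=\frac32(Y-w)$, we obtain
$$x^{-3}f_0V\mathcal LV=\big(x^{-3}(w^2-Y^2)\big)',\qquad xV\mathcal LV=\tfrac32VY-V^2+\tfrac14(xf_0V^2)'.$$
The proof of (4.2) gives $\|Y\|\le\frac12|Y(1)|+\frac38\|V\|$. We add the two identities and use $x^{-3}f_0+x=x^{-3}$:
$$\int_0^1x^{-3}V\mathcal LV\,dx\le-Y(1)^2+\tfrac34|Y(1)|\,\|V\|-\tfrac7{16}\|V\|^2\le-\tfrac14\|V\|^2.\qquad∎$$

For a smooth curve $\eta\mapsto W(\eta)\in\mathcal B_\eta$, we define the **residual**
$$\mathcal R[W]=F(W)+\big(\eta^2+\kappa[W]\eta\big)\partial_\eta W.$$
By (2.7), it takes values in $\mathcal B_0$. It vanishes when $W$ is a solution parametrized by $\eta$. In the rest of this section, $O(\cdot)$ applied to a function of $x$ is meant in every $C^j$.

**Lemma 5.2 (Approximate solutions).** *For every $J\ge1$ there is a polynomial curve $W_J(\eta)\in\mathcal B_\eta$ such that*
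$$\mathcal R[W_J]=O(\eta^{J+1}),\qquad W_J=\eta U_*+O(\eta^2),\qquad U_*=-\frac{1-x^3}{1-x^4}.$$

*Proof.* We start with $W_0=-\eta+\frac12\eta^2x$, whose residual is $O(\eta)$. Suppose that $\mathcal R[W_{J-1}]=\eta^J\varphi+O(\eta^{J+1})$. Then $\varphi\in\mathcal B_0$, and the curve $W_J=W_{J-1}-\eta^J\mathcal L^{-1}\varphi$ has residual $O(\eta^{J+1})$.

The coefficient of $\eta$ in $W_J$ is the unique element of $-1+\mathcal B_0$ annihilated by $\mathcal L$. It equals $U_*$, since $P(f_0U_*)=P(x^3-1)=-1$. ∎

### 5.2 The attraction estimate

**Proposition 5.3 (Attraction).** *Let $U$ arise from an initial data set. Let $W(\eta)\in\mathcal B_\eta$ be a smooth curve, defined for small $\eta>0$, such that $W$ and $\eta\partial_\eta W$ tend to zero in $C^\infty$ as $\eta\to0$. Set $V(s)=U(s)-W(\eta(s))$.*

1. *If $\mathcal R[W]=O(\eta^J)$, then $V=O(\eta^J)$.*
2. *If $\mathcal R[W]=0$, then $V=O(e^{-c_0s})$ for an absolute constant $c_0>0$.*

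*Proof.* We have $V\in\mathcal B_0$ and
$$V_s=F(U)-F(W)+R,\qquad R=\mathcal R[W]+\big(\kappa[U]-\kappa[W]\big)\eta\partial_\eta W.$$
Fix $k$ with $\alpha\ge32$. For large $s$, we have $a[U]\ge\frac12$, and the $C^{k+1}$ norms of $U,W$ are at most $1$. With $\mathfrak r=\|\mathcal R[W]\|_{C^k}$, the smoothness of $F$ and $\kappa$ gives, as $s\to\infty$,
$$\|R\|_{C^k}\le\mathfrak r+o(1)\|V\|_{C^5},\qquad\|V_s-\mathcal LV\|_{C^2}\le\mathfrak r+o(1)\|V\|_{C^5}.$$
Every $\varphi\in\mathcal B_0$ satisfies $\|\varphi\|\le\|x^{-3/2}\varphi\|\le\|\varphi\|_{C^2}$. With $C_2=C_2(k,1)$, we set
$$H=\|x^{-3/2}V\|,\qquad\Phi=\max\big([V]_k,\ C_2H\big).$$
By Lemma 3.1, $\|V\|_{C^5}\lesssim\Phi$. Consider a large time at which $\Phi>\mathfrak r$.

- If $\Phi=[V]_k$, then Lemma 3.4 gives $\rho\le(5+o(1))[V]_k$. Lemma 3.3 yields $\partial_s^+[V]_k\le-[V]_k$.

- If $\Phi=C_2H$, then Lemma 3.1 gives $H\le\|V\|_{C^2}\lesssim\|V\|^\sigma H^{1-\sigma}$, so that $H\lesssim\|V\|$. Since $V_s-\mathcal LV\in\mathcal B_0$, Lemma 5.1 yields
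$$HH_s\le-\tfrac14\|V\|^2+H\big(\mathfrak r+o(1)H\big).$$

There are therefore constants $\gamma,C>0$, depending only on $k$, such that for large $s$
$$\partial_s^+\Phi\le-\gamma\Phi\qquad\text{whenever }\Phi>C\mathfrak r.$$

In case 1, since $\eta_s/\eta\to0$, the function $\eta^{-J}\Phi$ decreases whenever it exceeds a fixed constant. It is thus bounded. As $k$ is arbitrarily large, Lemma 3.1 gives the claim.

In case 2, we fix one value of $k$ and obtain $\|V\|=O(e^{-\gamma s})$. Interpolating with the bounds on $V$ in $C^\infty$, we get the claim with $c_0=\gamma/2$. ∎

### 5.3 Proof of the main theorems

**Expansion to all orders.** We regard $U$ and $h$ as functions of $\eta$. By Lemma 5.2 and Proposition 5.3,
$$U=W_J(\eta)+O(\eta^{J+1})\qquad\text{for every }J.\tag{5.1}$$
Thus $\kappa[U]=O(\eta^2)$ and $E[U]$ have asymptotic expansions in powers of $\eta$ that do not depend on the data. From (2.8), (2.11) and (2.12),
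$$\log\frac h{h_\infty}=\int_0^\eta\frac{\kappa(t)}{t^2+\kappa(t)\,t}\,dt,\qquad u=\eta\,\frac{h_\infty}h,\qquad\mathfrak e=\Big(\frac{h_\infty}h\Big)^4E[U].\tag{5.2}$$
In particular, $U$ and $h-h_\infty$ are $O(1/v)$. This completes the proof of Theorem 1.2.

By (5.2), both $u=\eta+O(\eta^2)$ and $\mathfrak e$ have data-independent expansions in $\eta$. Eliminating $\eta$, we obtain a data-independent expansion $\mathfrak e\sim\sum\mathfrak e_ju^j$.

**Differentiability of the expansion.** All $s$-derivatives of $\mathfrak e$, $u$ and $\eta$ are bounded. Moreover, $\partial_u=-(u\eta)^{-1}\partial_s$ and $\eta\ge u$. Each $u$-derivative of $\mathfrak e$ is therefore bounded by a power of $1/u$.

Let $\varphi$ be the difference between $\mathfrak e$ and a smooth function with Taylor series $\sum\mathfrak e_ju^j$. On $[u/2,u]$ we use the interpolation inequality
$$\sup|\varphi^{(l)}|\lesssim\big(\sup|\varphi|\,\sup|\varphi^{(2l)}|\big)^{1/2}+u^{-l}\sup|\varphi|.\tag{5.3}$$
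It shows that all derivatives of $\varphi$ vanish to infinite order at $u=0$. Hence $\mathfrak e$ extends smoothly to $u=0$.

**The first coefficients.** Set $I=-\int_0^1U_*\,dx=\frac\pi8+\frac34\log2$. Since $\mathcal R[W_2]=O(\eta^3)$, estimate (5.1) gives
$$F(U)=-\eta^2U_*+O(\eta^3).\tag{5.4}$$
Integrating over $[0,1]$, we find $K(fU)(1)=-\eta+I\eta^2+O(\eta^3)$. Hence
$$\kappa=\tfrac14\eta^2-\tfrac12I\eta^3+O(\eta^4),\qquad\log\frac h{h_\infty}=\frac\eta4-\Big(\frac I4+\frac1{32}\Big)\eta^2+O(\eta^3).$$

Next, $\big(x^{-4}(a-f)\big)'=-\frac12x^{-3}aU^2$. Together with (2.9), this gives
$$-f_4=a(1)+\tfrac12\,\mathrm{f.p.}\!\int_0^1x^{-3}aU^2\,dx,$$
where the Hadamard finite part is a bounded linear functional of $aU^2\in C^3$. We have
$$(x^{-3}-x)U_*^2=x^{-3}-\frac1{(1+x)(1+x^2)}+U_*,$$
and the finite-part integral of this function is $-\frac12-\frac\pi4-\log2$. Consequently,
$$E[U]=1-\Big(\frac14+\frac\pi8+\frac{\log2}2\Big)\eta^2+O(\eta^3).$$
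Inserting these expansions in (5.2), with $\eta=u+\frac14u^2+O(u^3)$, we obtain
$$\mathfrak e=1-u+\frac{1+2\log2}8\,u^2+O(u^3).$$
This agrees with the formal result recorded in [18, equation (6)].

**Comparison of two solutions.** Let $\tilde U$ be a second solution, parametrized by $\eta$. By (5.4),
$$\eta\,\partial_\eta\tilde U=-\frac{F(\tilde U)}{\eta+\kappa[\tilde U]}=O(\eta).$$
Proposition 5.3 therefore applies with $W=\tilde U$. Since $(1/\eta)_s\to1$, we get $U(\eta)-\tilde U(\eta)=O(e^{-c_0/(2\eta)})$. By (5.2), at equal values of $\eta$,
$$|u-\tilde u|+|\mathfrak e(u)-\tilde{\mathfrak e}(\tilde u)|=O(e^{-c_0/(3\eta)}).$$
The function $\tilde{\mathfrak e}$ is Lipschitz near zero and $u/\eta\to1$. Hence $\mathfrak e(u)-\tilde{\mathfrak e}(u)=O(e^{-c_0/(4u)})$. Inequality (5.3) extends this to all derivatives, with $c_*=c_0/9$. This completes the proof of Theorem 1.3. ∎

## 6. Conclusions and perspectives

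**In summary.** Once a smooth boost-invariant solution contains a marginally trapped orbit on an ingoing slice with $\tau>0$, its exterior is regular for all later times. Its final horizon area determines the energy density to every order in $\tau^{-2/3}$, and the remaining dependence on the data is exponentially small in $\tau^{2/3}$.

**Outlook.** Some hypothesis on the data is needed, since anti-de Sitter space itself is boost-invariant and has $\varepsilon=0$. The simulations in [18] find an apparent horizon at or shortly after $\tau=0$ in every case considered; we have not proved that one must form. The constant $c_*$ is not sharp, and the sharp rate is expected to be given by the lowest quasinormal frequency. We have also not addressed the divergence of $\sum\mathfrak e_ju^j$ observed in [13], nor perturbations that break the symmetry.

## Appendix A. Derivation of the field equations

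**The affine gauge.** Consider
$$g=-\mathcal A\,dv^2+2\,dv\,dr+\Sigma^2\big(e^Bdy_\perp^2+e^{-2B}dy^2\big).$$
In this appendix a prime denotes $\partial_r$ and a dot denotes $\partial_v+\frac12\mathcal A\partial_r$. By [5, equations (4a)–(4e)], the equation $\mathrm{Ric}=-4g$ is equivalent to
$$\Sigma''+\tfrac12B'^2\Sigma=0,\qquad\Sigma(\dot\Sigma)'+2\Sigma'\dot\Sigma=2\Sigma^2,\qquad\Sigma(\dot B)'+\tfrac32(\Sigma'\dot B+B'\dot\Sigma)=0,\tag{A.1}$$
$$\ddot\Sigma+\tfrac12(\dot B^2\Sigma-\mathcal A'\dot\Sigma)=0,\qquad\mathcal A''+3B'\dot B-12\,\Sigma'\dot\Sigma/\Sigma^2+4=0.\tag{A.2}$$
This form of the metric is preserved by reparametrizations of the time variable, and $\mathcal G=-\frac12\mathcal A''$.

In [5] the time variable is $\tau$, and $\Sigma\sim r\tau^{1/3}$ as $r\to\infty$. Since $\Sigma''\le0$, we have $\Sigma'\ge\tau^{1/3}>0$. Thus $z=1/\Sigma$ is a coordinate, which leads to (1.1). If $\mathcal A=r^2+\mathcal A_4r^{-2}+\cdots$, then (1.3) gives $\varepsilon=-\frac34\mathcal A_4$, as in [5].

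**Proof of Proposition 2.1.** Given (1.1), define $r$ by $r_z=-a/z^2$. The metric takes the form above, the prime becomes $-(z^2/a)\partial_z$, the dot becomes $L$, and
$$\Sigma=\frac1z,\qquad\Sigma'=\frac1a,\qquad\dot\Sigma=\frac f{2z^2}.$$
Substitution turns (A.1) into (2.1).

Next, $(\log a)_z=-\frac12zB_z^2$ and $B_{vz}=Y_z+\frac12(fB_z)_z$. Hence
$$(L\log a)_z=-zB_zY_z+\tfrac14(f-zf_z)B_z^2=aB_z^2-\tfrac32B_zY,$$
which is (2.3).

Applying the commutator $[\partial_r,L]=\frac12\mathcal A'\partial_r$ to $\Sigma$, we obtain
$$\tfrac12\mathcal A'=\frac{2a-f}z+L\log a.$$
The first equation in (A.2) then becomes $aL(f/a)=2f(a-f)/z-zY^2$, which is (2.2).

Differentiating the formula for $\mathcal A'$ and using (2.3), we find
$$\mathcal A''=\frac{6f}a-4+\frac{3z^2B_zY}a.$$
This is the second equation in (A.2), which therefore follows from (2.1). It also gives (2.4). ∎
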